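\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\thh}{\widehat\theta}
\newcommand{\tht}{\widetilde\theta}
\newcommand{\Ah}{\widehat A}
\newcommand{\Bh}{\widehat B}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\norm}[1]{\lVert#1\rVert}
\title[Stability of LQ Self-Tuning Regulation]{Stability of Least-Squares Linear-Quadratic Self-Tuning Regulation for Nonminimum-Phase Plants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
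We study the self-tuning regulator that applies, at each step, the linear-quadratic optimal feedback for the current ordinary least squares model. We prove that it almost surely stabilizes every minimal scalar ARX plant of known order. The plant may be unstable and nonminimum phase, and its delay may be unknown. The regulator uses no projection, modification of the estimates, probing signal or initial stabilizing controller. The initial estimate must avoid an algebraic hypersurface that does not depend on the plant, and no null set of plants is excluded. The estimated models are uniformly stabilizable along almost every path, although we neither assume nor prove that they converge. The accumulated cost equals the sum of the optimal costs of the estimated models, up to $O(n^{1/2+\epsilon})$.
\end{abstract}
\maketitle

\section{Introduction}
A self-tuning regulator fits a model to past inputs and outputs and applies the feedback that would be correct if the model were exact. The minimum variance regulator of {\AA}str\"om and Wittenmark~\cite{AW73} cancels the plant zeros and therefore requires a minimum-phase plant. The classical remedy is to keep the least squares (LS) estimator and use a linear-quadratic (LQ) design instead~\cite{AW74,Karny85}. The first question about the resulting regulator is whether it stabilizes the plant.

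The plant in this paper is
\begin{equation}\label{plant}
A(z)y_t=B(z)u_t+w_t,\qquad
A(z)\triangleq1+\sum_{i=1}^pa_iz^i,\quad B(z)\triangleq\sum_{j=1}^qb_jz^j,
\end{equation}
with scalar output $y_t$, input $u_t$ and noise $w_t$, where $zy_t=y_{t-1}$. The orders $p,q\ge1$ are known and the coefficients are not.

For the minimum variance design, Guo and Chen~\cite{GC91} proved stability with known input gain, and Guo~\cite{Guo95} obtained a logarithm law. Liu~\cite{Liu26} recently treated an unknown gain without modifying the estimates, under a coprimeness condition. For general certainty-equivalent designs, Kumar~\cite{Kumar90} obtained stability under Gaussian noise for minimum-phase plants outside a Lebesgue null set. His method rests on convergence of the LS estimates, which can fail on such a set~\cite{NR94}.

Without the minimum-phase property, the estimated model may approach an unstable pole-zero cancellation, where the design breaks down. This is the stabilizability problem of indirect adaptive control~\cite{deL84}. The available solutions change the algorithm. They correct the estimate~\cite{LZ94,CC97}, confine it to a known set of stabilizable models~\cite{CK98,PC98,Bartos25}, or combine weighted LS with random regularization~\cite{Guo96,LZ26}. Regret bounds for certainty-equivalent LQ control typically use probing and a known stabilizing controller~\cite{SF20}. To our knowledge, stability of the unmodified regulator for nonminimum-phase plants has remained open, even for Gaussian noise.

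There are two obstacles. First, the information in some parameter direction may stay too small for the estimates to settle. Near a cancellation, very small changes in the estimate then cause large changes in the feedback. Second, the LQ design has no uniform stability margin. Every estimated closed loop could be stable while the actual loop approaches one with a unit root.

We show that neither obstacle prevents stability. Almost surely, the estimated models are uniformly stabilizable and the average energy of the input and output is bounded. This holds for every plant with coprime $A,B$ and the correct order.

The proof splits paths by the growth of the smallest information eigenvalue. If it is infinitely often much larger than the logarithm of the signal energy, the data force every later model to be stabilizable. Otherwise the data nearly obey a fixed linear control law, and we must prove that this law is stabilizing. A Bernstein inequality for algebraic functions shows that the regulator's short-term plan usually obeys the same law. This gives polynomial growth and reduces the problem to a unit root. At a unit root, the LS information in one direction can grow only at sparse times. An LS energy identity then confines the noise to a region that it leaves on a positive fraction of time scales.

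Sections~\ref{s:model} and~\ref{s:main} state the problem and the results. Section~\ref{s:crit} reduces them to uniform stabilizability. Sections~\ref{s:fast} and~\ref{s:slow} treat the two kinds of paths, and Section~\ref{s:unit} excludes unit roots.

\subsection{Notation}
For a polynomial $Q$, $|Q|$ is the Euclidean norm of its coefficients. Degrees are bounded in terms of $d\triangleq p+q$ unless stated otherwise, so $|QQ'|\asymp|Q||Q'|$. We write $\norm{\cdot}_1$ for the $\ell^1$ norm of the coefficients of a power series, and $\Delta v_t\triangleq v_{t+1}-v_t$. Positive constants $c,C$, and those implicit in $O$, $\lesssim$ and $\asymp$, may vary from line to line and depend on the sample path. Null sets are discarded without comment.

\section{Problem Formulation}\label{s:model}
\subsection{Model and regulator}
With
\[
\theta\triangleq(a_1,\dots,a_p,b_1,\dots,b_q)^T,\qquad
\ph_t\triangleq(-y_t,\dots,-y_{t-p+1},u_t,\dots,u_{t-q+1})^T,
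\]
the plant is $y_{t+1}=\theta^T\ph_t+w_{t+1}$, $t\ge0$. The state $x_t$ is $\ph_t$ with $u_t$ deleted. For $a\in\C^d$, let $a_A$ and $a_B$ be the polynomials without constant term whose coefficients are the first $p$ and the last $q$ entries of $a$. A model $\vt\in\R^d$ has polynomials $A_\vt\triangleq1+\vt_A$ and $B_\vt\triangleq\vt_B$.

Fix $\rho>0$. If $A_\vt,B_\vt$ are coprime, let $u_t=K(\vt)x_t$ be the stabilizing feedback that minimizes the long-run average of $y_t^2+\rho u_t^2$ for the model $\vt$. Denote the minimum by $\mathcal C(\vt)$. The regulator is
\begin{equation}\label{reg}
\begin{gathered}
u_t=K(\thh_t)x_t,\qquad P_{t+1}^{-1}=P_t^{-1}+\ph_t\ph_t^T,\\
\thh_{t+1}=\thh_t+P_{t+1}\ph_t(y_{t+1}-\thh_t^T\ph_t),
\end{gathered}
\end{equation}
with fixed $x_0$, $\thh_0$ and $P_0>0$. Write $\Ah_t,\Bh_t$ for the polynomials of $\thh_t$.

\subsection{Assumptions}
\begin{assumption}\label{a:noise}
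The $w_t$, $t\ge1$, are i.i.d.\ and sub-Gaussian, with mean zero and variance $\sigma^2$. Their density is bounded, and bounded away from zero on compact sets.
\end{assumption}
\begin{assumption}\label{a:plant}
$A$ and $B$ are coprime, and $(a_p,b_q)\ne(0,0)$.
\end{assumption}
Let $\F_t\triangleq\sigma(w_1,\dots,w_t)$. Appendix~\ref{app:alg} constructs a nonzero polynomial $\delta$ on $\R^d$, depending only on $p,q,\rho$, whose zeros include all models that are not coprime. We assume
\begin{equation}\label{init}
\delta(\thh_0)\ne0.
\end{equation}

\subsection{Control objective}
Put $r_n\triangleq2+n+\sum_{t<n}|\ph_t|^2$. Stability means that $r_n=O(n)$ almost surely. We measure the stabilizability of a model by
\[
g(\vt)\triangleq\inf\{\norm Y_1+\norm U_1:\ A_\vt Y-B_\vt U=1\}\in[1,\infty],
\]
where $Y,U$ are real power series in $z$. It blows up as $A_\vt,B_\vt$ approach a common zero in the closed unit disc.

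\section{Main Results}\label{s:main}
\begin{theorem}\label{t:main}
Under Assumptions~\ref{a:noise}--\ref{a:plant} and~\eqref{init}, the regulator~\eqref{reg} is almost surely defined for all $t$, and
\[
\limsup_{n\to\infty}\frac1n\sum_{t<n}(y_t^2+u_t^2)<\infty\quad\text{a.s.}
\]
Moreover, $|y_n|+|u_n|=O(n^\epsilon)$ almost surely for every $\epsilon>0$.
\end{theorem}

\begin{theorem}\label{t:cost}
Under the same conditions, almost surely, $\sup_tg(\thh_t)<\infty$, $\sup_t\mathcal C(\thh_t)<\infty$, and for every $\epsilon>0$,
\begin{equation}\label{cost}
\sum_{t<n}(y_t^2+\rho u_t^2)=\sum_{t<n}\mathcal C(\thh_t)+O(n^{1/2+\epsilon}).
\end{equation}
\end{theorem}
Sections~\ref{s:crit}--\ref{s:unit} prove both theorems.

\begin{remark}
The zeros of $A$ and $B$ may lie anywhere, including on the unit circle, and leading coefficients $b_1,b_2,\dots$ may vanish. We do not claim that the average cost is optimal. Self-tuning to the optimal law is not expected for general quadratic costs~\cite{LKS85}.
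\end{remark}
\begin{remark}
With two inputs, exceptional plants do exist. Take $y_{t+1}=2y_t+b^Tu_t+w_{t+1}$, the cost $y_t^2+\rho|u_t|^2$ and $P_0=I$. The inputs and the estimates of $b$ remain parallel to the initial estimate of $b$. No plant with $b$ orthogonal to that estimate is stabilized.
\end{remark}

\section{Stability under Uniform Stabilizability}\label{s:crit}
\subsection{LS estimates and the partial state}
Put $\tht_t\triangleq\thh_t-\theta$, $\varepsilon_t\triangleq-\tht_t^T\ph_t$, $e_{t+1}\triangleq w_{t+1}+\varepsilon_t$, and
\[
h_t\triangleq\ph_t^TP_t\ph_t,\quad \nu_t\triangleq\frac{\varepsilon_t^2}{1+h_t},\quad
\kappa_t\triangleq\operatorname{tr}(P_t-P_{t+1}),\quad \norm a_n^2\triangleq a^*P_n^{-1}a.
\]
The norm $\norm a_n$ is nondecreasing in $n$ and $|a|\lesssim\norm a_n$. For any adapted regressors, the LS estimates of~\cite{LW82} and~\cite[Corollary~3.1]{Guo95}, with the determinant lemma, give
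\begin{equation}\label{ls}
\norm{\tht_n}_n^2+\sum_{t<n}\nu_t+\sum_{t<n}\log(1+h_t)\lesssim\log r_n.
\end{equation}
We also have $\sum_t\kappa_t\le\operatorname{tr}P_0$ and
\begin{equation}\label{step}
|\Delta\thh_t|\le s_t\triangleq\sqrt{\kappa_t}\,(|w_{t+1}|+\sqrt{\nu_t}),\qquad \sum_{t<n}s_t^2\lesssim\log r_n.
\end{equation}

Extend $y,u$ by zero before their initial values, and define $w_t$ for $t\le0$ by~\eqref{plant}. Choose polynomials $\alpha,\beta$ of degree less than $d$ with $\alpha B+\beta A=1$, and put $\chi\triangleq\alpha y+\beta u$. Then $y=B\chi+\beta w$ and $u=A\chi-\alpha w$. For any pairs of polynomials $a=(a_A,a_B)$ and $b$, define
\[
\omega^a\triangleq a_Bu-a_Ay,\quad M_a\triangleq a_BA-a_AB,\quad N_a\triangleq a_A\beta+a_B\alpha,
\]
and $[a,b]\triangleq a_Bb_A-a_Ab_B$. Substitution gives
\begin{equation}\label{elim}
M_a\chi=\omega^a+N_aw,\qquad M_b\omega^a-M_a\omega^b=[a,b]w.
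\end{equation}
For $a\in\C^d$ we have $\omega^a_t=a^T\ph_{t-1}$, so $\sum_{t\le n}|\omega_t^a|^2\lesssim\norm a_n^2$. By Assumption~\ref{a:plant}, $a\mapsto M_a$ is a bijection from $\C^d$ onto the polynomials of degree at most $d$ that vanish at $0$. In particular $|M_a|\asymp|a|$. Lemma~\ref{l:noise}(i) and~\eqref{elim} give, for large $n$,
\begin{equation}\label{cross}
|[a,b]|\lesssim n^{-1/2}(|b|\norm a_n+|a|\norm b_n),\qquad a,b\in\C^d.
\end{equation}

\subsection{The value function}
Write the feedback $K(\vt)$ as $R_\vt u+S_\vt y=0$ with $R_\vt(0)=1$. The closed-loop polynomial $\Pi_\vt\triangleq A_\vt R_\vt+B_\vt S_\vt$ has $\Pi_\vt(0)=1$ and no zero in the closed disc, so its coefficients are bounded. A subscript $t$ will mean $\vt=\thh_t$.

The return difference identity of LQ control says that $\rho|A_\vt|^2+|B_\vt|^2$ is a constant multiple of $|\Pi_\vt|^2$ on the unit circle. Averaging bounds the multiple by $C(1+|\vt|^2)$. By the maximum principle,
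\begin{equation}\label{spec}
|A_\vt(z)|+|B_\vt(z)|\lesssim(1+|\vt|)\,|\Pi_\vt(z)|,\qquad |z|\le1.
\end{equation}

Let $W$ be diagonal, with $p$ entries $1/p$ followed by $q$ entries $\rho/q$. Let $\Phi(\vt,x)$ be the minimum of $\sum_{j\ge0}\ph_j^TW\ph_j$ over noise-free trajectories of $\vt$ from $x$. This sum differs from $\sum_j(y_j^2+\rho u_j^2)$ by a function of $x$, so $K(\vt)$ attains the minimum. If $\mathbf e$ is the state with current output $1$ and other entries $0$, then $\mathcal C(\vt)=\sigma^2\Phi(\vt,\mathbf e)$.

\begin{lemma}\label{l:value}
We have $|x|^2\lesssim\Phi(\vt,x)\lesssim g(\vt)^2(1+|\vt|^2)|x|^2$, $\Phi(\vt,\mathbf e)\lesssim g(\vt)^2$, and
\[
\Phi(\vt',x)^{1/2}\le(1+Cg(\vt')|\vt-\vt'|)\,\Phi(\vt,x)^{1/2}.
\]
\end{lemma}
\begin{proof}
A solution of $A_\vt Y-B_\vt U=1$ is a trajectory from $\mathbf e$. If a sequence $(y,u)$ violates the model equation by $f$ at future times, then $(y-Yf,u-Uf)$ satisfies it and has the same initial state. Apply this to the zero continuation of $x$ for the first upper bound. For the last bound, apply it in the model $\vt'$ to the optimal trajectory of $\vt$.
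\end{proof}

\subsection{A stability criterion}
\begin{lemma}\label{l:crit}
For $g_0<\infty$ and $0<\epsilon<1$ there is a random $T_0$ with the following property. If $T\ge T_0$ and $g(\thh_t)\le g_0$ for $T\le t\le n$, then
\begin{equation}\label{tame}
\max_{T\le t\le n}|\ph_t|\le n^\epsilon r_T^2.
\end{equation}
Consequently, all conclusions of Section~\ref{s:main} hold on $\{\sup_tg(\thh_t)<\infty\}$.
\end{lemma}
\begin{proof}
Put $L=\log r_n$ and $f_t=\Phi(\thh_t,x_t)^{1/2}$, so $|\ph_t|\lesssim f_t\lesssim\sqrt L\,|x_t|$. The state $x_{t+1}$ is its model prediction plus $e_{t+1}\mathbf e$. The Bellman equation and Lemma~\ref{l:value} give
\[
f_{t+1}\le(1+Cs_t)\{(1-c/L)f_t+C|e_{t+1}|\}.
\]
As in~\cite{GC91}, $h_t\le1+\kappa_t|\ph_t|^2$. Hence $|e_{t+1}|\lesssim\sqrt L+s_tf_t$, and
\[
f_{t+1}\le e^{Cs_t-c/L}f_t+Ce^{Cs_t}\sqrt L.
\]
On an interval of length $\ell$ in $[T,n)$, Lemma~\ref{l:noise}(i) and~\eqref{ls} give $\sum s_t\le\eta_T\sqrt{\ell+L}$, where $\eta_T\to0$ because $\sum_t\kappa_t<\infty$. Also $C\eta_T\sqrt{\ell+L}-c\ell/(2L)\lesssim\eta_TL$ uniformly in $\ell$. Iterating, and using $|x_T|^2\lesssim r_T$, we obtain $|\ph_t|\le r_n^{\epsilon/4}r_T$ for large $T$. Summing the squares gives $r_n\le(3nr_T^2)^2$, and~\eqref{tame} follows.

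If $g(\thh_t)$ is bounded, then $|\ph_t|\le t^{o(1)}$ and $\log r_n\lesssim\log n$. By the Bellman equation and Lemma~\ref{l:value},
\[
\Delta f_t^2=-\ph_t^TW\ph_t+\gamma_te_{t+1}+\Phi(\thh_t,\mathbf e)e_{t+1}^2+O(t^{o(1)}s_t),
\]
where $\gamma_t$ is $\F_t$-measurable and $|\gamma_t|\le t^{o(1)}$. Sum this identity. We have $\sum_{t<n}\varepsilon_t^2\le n^{o(1)}$ and $\sum_{t<n}s_t\le n^{1/2+o(1)}$, and the martingale terms are at most $n^{1/2+o(1)}$. This proves~\eqref{cost}. Finally $\mathcal C(\thh_t)\lesssim g(\thh_t)^2$.
\end{proof}

It remains to prove that $g(\thh_t)$ is bounded. Let $v_n$ be a measurably chosen unit eigenvector for the smallest eigenvalue $\norm{v_n}_n^2$ of $P_n^{-1}$. For a pair $\mathbf c=(R,S)$, write $a\diamond\mathbf c\triangleq a_AR+a_BS$.

\section{Paths with Fast Information Growth}\label{s:fast}
\begin{lemma}\label{l:fast}
If $\limsup_n\norm{v_n}_n^2/\log r_n=\infty$, then $\sup_tg(\thh_t)<\infty$.
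\end{lemma}
\begin{proof}
Put $\mathbf c_t=(R_t,S_t)$ and $H_t=(R_t,-S_t)/\Pi_t$, so $g(\thh_t)\le\norm{H_t}_1$. By continuity of $K$, there are $\eta,g_1>0$ such that $|\tht_t|\le\eta$ implies $\norm{H_t}_1\le g_1$. Put $g_0=2g_1+2$. Choose a large $T$ at which $\norm{v_T}_T^2/\log r_T$ is large, and set $n_0=\lceil r_T^{200}\rceil$ and $n_{k+1}=n_k^2$.

Suppose that $g(\thh_t)\le g_0$ on $[T,n]$. By~\eqref{tame} with $\epsilon=1/100$,
\begin{equation}\label{fast0}
\norm{\tht_{n+1}}_{n+1}^2\lesssim\log(nr_T),
\end{equation}
with a constant independent of $T$. Since $|\tht_{n+1}|\norm{v_T}_T\le\norm{\tht_{n+1}}_{n+1}$, induction gives $|\tht_t|\le\eta$ on $[T,2n_0]$.

Now let $n=n_k$ and suppose that $g(\thh_t)\le g_0$ on $[T,2n]$. There $|\ph_t|\lesssim n^{1/50}$. By Lemma~\ref{l:value}, $K(\thh_t)$ and its Lipschitz constant on these models are $O(\log^Cn)$. The zeros of $\Pi_t$ have modulus at least $1+c/\log n$, so $\norm{1/\Pi_t}_1\lesssim\log^Cn$.

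By~\eqref{step}, some window of length $\lfloor n^{1/8}\rfloor$ in $[n,2n]$ has $\sum|\Delta\thh_s|\lesssim n^{-3/8}\sqrt{\log n}$. Let $t_k$ be its right endpoint. On this window $R_{t_k}u+S_{t_k}y=O(n^{-1/3})$. Apply the second identity in~\eqref{elim} with $b=(-S_{t_k},R_{t_k})$ on the window, and use Lemma~\ref{l:noise}(i). This gives
\begin{equation}\label{anchor}
|a\diamond\mathbf c_{t_k}|\le n_k^{-1/20}\norm a_{t_k},\qquad a\in\R^d.
\end{equation}

We prove by induction that $g(\thh_t)\le g_0$ on $[T,2n_k]$ and that
\[
\norm{H_{t_k}}_1\le g_1+\sum_{i<k}n_i^{-1/30}\le g_1+1.
\]
This holds for $k=0$. Assume it for $k$, and write $t=t_k$. Let $t<s\le2n_{k+1}$, and suppose that the bound on $g$ holds before $s$. By~\eqref{fast0} and~\eqref{anchor},
\[
\Ah_sR_t+\Bh_sS_t=\Pi_t+(\tht_s-\tht_t)\diamond\mathbf c_t=\Pi_t+O(n_k^{-1/21}).
\]
Divide by $\Pi_t$ and invert in $\ell^1$. Then $g(\thh_s)\le2\norm{H_t}_1\le g_0$, so the bound on $g$ extends to $2n_{k+1}$.

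Put $t'=t_{k+1}$. If $|\tht_{t'}|\le\eta$, then $\norm{H_{t'}}_1\le g_1$. Otherwise, $\tht_{t'}\diamond\mathbf c_t$ and $\tht_{t'}\diamond\mathbf c_{t'}$ are both $O(n_k^{-1/21})$. Eliminating the components of $\tht_{t'}$ gives $R_tS_{t'}-R_{t'}S_t=O(n_k^{-1/22})$. For $s=t,t'$ we also have $\Pi_s=AR_s+BS_s+O(n_k^{-1/21})$. Writing $H_t-H_{t'}$ over the denominator $\Pi_t\Pi_{t'}$ now gives $\norm{H_t-H_{t'}}_1\le n_k^{-1/30}$. This completes the induction.
\end{proof}

\section{Paths with Slow Information Growth}\label{s:slow}
From now on we consider paths with
\begin{equation}\label{slow}
\norm{v_n}_n^2\lesssim\log r_n.
\end{equation}

\subsection{An exponential bound}
Let $\varrho_t\in(0,\infty]$ be the distance from $0$ to the nearest complex zero of the polynomial $e\mapsto\delta(\thh_t+eP_{t+1}\ph_t)$.

\begin{lemma}\label{l:exp}
We have $\log r_n=O(n)$ and $\sum_{t<n}\log^+(1/\varrho_t)=O(n)$.
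\end{lemma}
\begin{proof}
For real $e$ and complex $\zeta\ne0$,
\[
\log|1-e/\zeta|\ge\log^+(1/|\zeta|)-\log(2+2|e|)-\log^+(1/|e-\zeta|).
\]
Apply this with $e=e_{t+1}$ to each zero of the polynomial above. The zeros are $\F_t$-measurable and the noise density is bounded. Hence the last terms have bounded conditional second moments, and their sum over $t<n$ is $O(n)$. By~\eqref{ls}, $\sum_{t<n}\log(2+2|e_{t+1}|)\lesssim n+\log r_n$. Therefore
\begin{equation}\label{deltabound}
\log|\delta(\thh_n)|\ge\sum_{t<n}\log^+(1/\varrho_t)-C(n+\log r_n).
\end{equation}
By~\eqref{gain}, $\log r_{n+1}\lesssim n+\log r_n$, so $\log r_n\le e^{Cn}$. By~\eqref{elim} and~\eqref{slow}, the $\ell^2$ norm of $M_{v_n}\chi$ up to time $n$ is at most $e^{Cn}$. Lemma~\ref{l:growth} now gives $\log r_n=O(n)$. The second claim follows from~\eqref{deltabound} and $|\thh_n|^2=O(n)$.
\end{proof}

\subsection{The plan of the regulator}
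The \emph{plan} at time $t$ is the noise-free trajectory of the model $\thh_t$ under $K(\thh_t)$, started from $x_t$. Let $\psi_{t,0}=\ph_t,\psi_{t,1},\dots$ be its regressors, and put $Z_t^j\triangleq|P_t^{1/2}\psi_{t,j}|$.

\begin{lemma}\label{l:plan}
For every $j$, the upper density of $\{t:Z_t^j>\Lambda\}$ tends to zero as $\Lambda\to\infty$.
\end{lemma}
\begin{proof}
Call a sequence with this property tight. By~\eqref{ls} and Lemma~\ref{l:exp}, the sequences $h_t$, $|\varepsilon_t|$ and $1/\varrho_t$ are tight. In particular $Z_t^0=\sqrt{h_t}$ is tight.

Suppose that $Z^j$ is tight. Given $\F_t$, regard $P_{t+1}^{1/2}\psi_{t+1,j}$ as a function $f(e)$ of $e=e_{t+1}$. Its entries are polynomials in $e$ and $K(\thh_t+eP_{t+1}\ph_t)$. By Appendix~\ref{app:alg}, they are algebraic of bounded degree and holomorphic for $|e|<\varrho_t$. At $e=0$ the model and its plan are unchanged. Since $P_t\preceq(1+h_t)P_{t+1}$,
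\[
|f(0)|=|P_{t+1}^{1/2}\psi_{t,j+1}|\ge Z_t^{j+1}/\sqrt{1+h_t}.
\]

Fix $\Lambda_1\ge1$, and consider times at which $h_t,|\varepsilon_t|,2/\varrho_t\le\Lambda_1$ and $Z_t^{j+1}>C\Lambda_1\Lambda$. By Lemma~\ref{l:bern}, $|f|>\Lambda$ on at least half of $[-1/\Lambda_1,1/\Lambda_1]$. Thus $\mathbb P(Z_{t+1}^j>\Lambda\mid\F_t)\ge p_1>0$, with $p_1$ independent of $\Lambda$. By the martingale strong law, the upper density of these times is at most $p_1^{-1}$ times that of $\{Z^j>\Lambda\}$. Let $\Lambda\to\infty$ and then $\Lambda_1\to\infty$.
\end{proof}

Call $t$ \emph{good} if $Z_t^j\le\log t$ for all $j\le10d$. Good times have density one. At a good time, extend the data by the plan, and define $\chi$, $\omega^a$ and $w=Ay-Bu$ for the extended signals. The identities~\eqref{elim} remain valid, and
\begin{equation}\label{ext}
\begin{gathered}
w_s=\omega_s^{\tht_t}\quad(s>t),\qquad
|\omega_s^a|\lesssim\norm a_t\log t\quad(s\le t+10d),\\
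(\Pi_ty)_s=(\Pi_tu)_s=0\quad(s\ge t+d).
\end{gathered}
\end{equation}
The last line is the Cayley--Hamilton theorem.

\subsection{A polynomial bound and the limit controller}
\begin{lemma}\label{l:poly}
We have $\log r_n=O(\log n)$.
\end{lemma}
\begin{proof}
At a good time $t$, equations~\eqref{elim}, \eqref{slow} and~\eqref{ext} give $(M_{v_t}\chi)_s=O(t)$ for $s\le t+10d$. Factor $M_{v_t}=DD'$, where $D$ is monic and contains the zeros in $|z|\le1-1/t$. Put $\eta=D'\chi$. Then $D\eta=O(t)$ up to time $t+10d$, and $\Pi_t\eta=0$ from time $t+3d$.

At the zeros of $D$ we have $|\Pi_t|\ge t^{-d}$. So the Bezout identity for $D,\Pi_t$ has coefficients $O(t^C)$, and $\eta_s=O(t^C)$ for $t+4d\le s\le t+10d$. Solving $D\eta=O(t)$ backward extends this bound to all earlier times. Since $|D'(0)|\asymp1$ and $D'$ has no zero in $|z|\le1-1/t$, solving $D'\chi=\eta$ forward gives $\chi_s=O(t^C)$ for $s\le t$. Every late interval $[n,2n]$ contains a good time.
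\end{proof}

\begin{lemma}\label{l:limit}
There is a coprime pair $\bar{\mathbf c}=(\bar R,\bar S)$ of real polynomials such that
\begin{equation}\label{limit}
|a\diamond\bar{\mathbf c}|\lesssim n^{-c}\norm a_n,\qquad a\in\C^d.
\end{equation}
The polynomial $\bar\Pi\triangleq A\bar R+B\bar S$ has no zero in $|z|<1$.
\end{lemma}
\begin{proof}
For unit vectors $a,b$, put $|a(z)|^2=|a_A(z)|^2+|a_B(z)|^2$ and
\[
\operatorname{dist}(a,b)=\int_{|z|=1}\frac{|[a,b](z)|}{|a(z)||b(z)|}\,|dz|.
\]
The integrand is a chordal distance, so this is a pseudometric. The integrand is at most one, and $\{|a(z)|\le s\}$ has length $O(s^{1/d})$. Hence $|[a,b]|\lesssim\operatorname{dist}(a,b)\lesssim|[a,b]|^c$. By~\eqref{cross}, $\operatorname{dist}(v_n,v_{n'})\lesssim n^{-c}$ for $n\le n'\le2n$. Dyadic summation extends this to all $n'\ge n$.

Let $v_\infty$ be a limit point of $v_n$, so $|[v_n,v_\infty]|\lesssim n^{-c}$. Write $v_\infty=M_0\cdot(-\bar S,\bar R)$ with a polynomial $M_0$ and coprime $\bar R,\bar S$. The identity $[a,v_\infty]v_n=[a,v_n]v_\infty+[v_n,v_\infty]a$ and~\eqref{cross} prove~\eqref{limit}.

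Put $\bar N\triangleq\bar R\alpha-\bar S\beta$. Then $\bar R=\beta\bar\Pi+B\bar N$ and $\bar S=\alpha\bar\Pi-A\bar N$, so $\bar\Pi$ and $\bar N$ are coprime. Also $M_{v_\infty}=M_0\bar\Pi\ne0$ and $N_{v_\infty}=M_0\bar N$.

Along a subsequence with $v_n\to v_\infty$, factor $M_{v_n}=D_nD_n'$. Here $D_n$ is monic and converges to the factor $D$ of $M_0\bar\Pi$ containing its zeros in $|z|<1$. Put $\eta=D_n'\chi$, and solve $D_n\eta=N_{v_n}w+\omega^{v_n}$ backward from time $n$. By Lemma~\ref{l:poly}, for $s\le n/2$,
\[
\eta_s=\sum_{j\ge s-n}\gamma_{n,j}w_{s-j}+\text{a remainder of $\ell^2$ norm }O(\sqrt{\log n}).
\]
The $\gamma_{n,j}$ are the Laurent coefficients of $N_{v_n}/D_n$ on the unit circle, and they decay geometrically, uniformly in $n$. For fixed $i\ge1$ it follows that
\[
\frac1n\sum_{s\le n/2}\eta_sw_{s+i}=\frac{\sigma^2}{2}\gamma_{n,-i}+o(1).
\]
On the other hand, $\eta_s$ is a linear functional of the adapted vector $(\chi_s,\dots,\chi_{s-d})$. Apply the first bound in~\eqref{ls} to that regressor, with response $w_{s+i}$. By the Cauchy--Schwarz inequality, the sum on the left is $O(\sqrt{n\log n})$. Thus $\gamma_{n,-i}\to0$, and $D$ divides $M_0\bar N$. A zero of $\bar\Pi$ in the open disc would therefore be a zero of $\bar N$, which is impossible.
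\end{proof}

By~\eqref{ls} and~\eqref{limit}, $\Ah_n\bar R+\Bh_n\bar S\to\bar\Pi$. If $\bar\Pi$ has no zero on the unit circle, then $g(\thh_n)$ is bounded. The next section shows that this is the case almost surely.

\section{Exclusion of Unit Roots}\label{s:unit}
Suppose that $\bar\Pi$ has a zero $\lambda$ of multiplicity $m$ with $|\lambda|=1$. Put $\nabla\triangleq1-z/\lambda$. The zero $\lambda$ depends on the whole path. Accordingly, each probabilistic estimate below is either uniform in $\lambda$ or applied to adapted quantities.

Let $\mathcal K\triangleq\{a\in\C^d:a\diamond\bar{\mathbf c}=0\}$. Each $v\in\mathcal K$ has the form $M_0\cdot(-\bar S,\bar R)$, with $M_v=M_0\bar\Pi$ and $N_v=M_0\bar N$. By~\eqref{limit} and Lemma~\ref{l:poly}, there is a constant $k_0$ with the following property:
\begin{equation}\label{proj}
\text{if $n\ge T^{k_0}$, each $a$ has some $v\in\mathcal K$ with }\norm{v-a}_T\lesssim T^{-1}\norm a_n.
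\end{equation}

\subsection{Near cancellation in the model}
\begin{lemma}\label{l:pin}
For some $c>0$, the times with $|\Ah_t(\lambda)|+|\Bh_t(\lambda)|\le t^{-c}$ have density one.
\end{lemma}
\begin{proof}
Consider $t\in[T,2T]$. By~\eqref{slow} and~\eqref{proj}, there is a unit $v\in\mathcal K$ with $\norm v_{3T}^2\lesssim\log T$. Put $c_i=(10d)^{-i-1}$. For some $0\le i\le d$, the polynomial $M_v$ has no zero with $T^{-c_i}<|z-\lambda|\le T^{-c_{i+1}}$. Put $\ell=\lfloor T^{c_i}\rfloor$ and $r=T^{-c_{i+1}}$, so $r^{-d}\asymp\ell^{1/10}$. Let $z_j$ be the zeros within $T^{-c_i}$ of $\lambda$, and define
\[
D=\prod_j(1-z/z_j),\qquad \Xi=\prod_j\bigl(1-(z/z_j)^\ell\bigr),\qquad \eta=(M_v/D)\chi.
\]
Then $D\eta=N_vw+\omega^v$.

Suppose that $s$ is good and $|\Pi_s(\lambda)|\ge r$. Then $|\Pi_s(z_j)|\ge r/2$, so the Bezout identity for $D,\Pi_s$ has coefficients $O(r^{-d})$. Arguing with~\eqref{ext} as in Lemma~\ref{l:poly}, with only $O(d)$ backward steps, we obtain
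\begin{equation}\label{etasmall}
|\eta_s|\lesssim\ell^{1/10}\log^CT.
\end{equation}

Next, $\Xi\eta=Qw+(\Xi/D)\omega^v$, where $Q=N_v\Xi/D$ has degree $O(\ell)$. Since $\norm{\Xi/D}_1\lesssim\ell^d$, the last term has modulus at most one at all but $o(T)$ times. We can write $N_v/D=N'/\nabla^m$ for a polynomial $N'$ with $|N'(\lambda)|\gtrsim r^d$. Modulo $z^\ell$ we have $\nabla^{m-1}Q=N'/\nabla$. All but $O(1)$ of the first $\ell$ coefficients of this series have modulus $|N'(\lambda)|$. Hence $|Q|\gtrsim\sqrt\ell\,r^d\asymp\ell^{2/5}$.

The possible $Q$ depend on $\ell$, the $z_j$ and $N_v$, with Lipschitz constant $T^C$. They thus have a deterministic $T^{-2}$-net of size $T^C$. By Lemma~\ref{l:noise}(ii), $|(\Xi\eta)_t|\gtrsim\ell^{2/5}/\log T$ at all but $o(T)$ times.

The value $(\Xi\eta)_t$ is a bounded combination of $\eta_t,\eta_{t-\ell},\dots,\eta_{t-d\ell}$. Except for $o(T)$ values of $t$, all these times are good. By~\eqref{etasmall}, one of them, say $s$, has $|\Pi_s(\lambda)|<r$. By~\eqref{spec}, $|\Ah_s(\lambda)|+|\Bh_s(\lambda)|\lesssim r\sqrt{\log T}$. Finally, \eqref{step} gives $|\thh_t-\thh_s|\le T^{-1/4}$ for all but $o(T)$ values of $t$.
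\end{proof}
Call the times in Lemma~\ref{l:pin} \emph{cancelling}. Since
\begin{equation}\label{oneplus}
1+N_{\tht_t}=\Ah_t\beta+\Bh_t\alpha,
\end{equation}
we have $N_{\tht_t}(\lambda)=-1+O(t^{-c})$ at these times.

\subsection{Information in one direction}
Let $J\to\infty$ and consider the scales $T=2^j$, $J\le j<2J$. We write $\approx$ for equality up to an error that is $O(J^{-k})$ for every $k$. We write $O_*(1)$ and $o_*(1)$ for boundedness and convergence to zero in probability when $j$ is uniform on this range and the sample path is fixed. Throughout, $0<\tau_0<\tau_1$ are arbitrary fixed powers of two.

Apply~\eqref{proj} to $\tht_n$ at a cancelling time $n\asymp2^{3k_0J}$, and normalize. This gives $v\in\mathcal K$ with
\begin{equation}\label{vdef}
N_v(\lambda)=1,\qquad \norm v_{2^{3J}}^2\lesssim J,\qquad M_v=\nabla^mM^\circ.
\end{equation}
Here $M^\circ(\lambda)=(\bar\Pi/\nabla^m)(\lambda)/\bar N(\lambda)$ is nonzero and independent of $J$.

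Put $t_0=2^{\lfloor J/2\rfloor}$. By~\eqref{limit}, $M_{v_{t_0}}$ has a zero within $O(t_0^{-c})$ of $\lambda$. Its radial projection $\mu$ onto the circle satisfies $\mu\approx\lambda$. It is one of at most $d$ $\F_{t_0}$-measurable candidates. The probability estimates involving $\mu$ are applied to all candidates at once.

For $t_0\le s\le2^{3J}$, let $q_s$ minimize $\norm a_s$ subject to $N_a(\mu)=1$. Put $I_s\triangleq\norm{q_s}_s^2$ and $\xi_s\triangleq q_s^T\ph_{s-1}$. Thus $I_s$ is a Schur complement of the information matrix, and $\xi_s$ is its recursive residual. Liu~\cite[Lemma~4.1]{Liu26} uses these quantities to bound information from below. We need an upper bound on the residuals. By minimality and~\eqref{vdef},
\begin{equation}\label{schur}
|\xi_s|^2\le I_s-I_{s-1},\qquad I_s\lesssim J.
\end{equation}

\begin{lemma}\label{l:sparse}
$T^{-1/2}\sum_{\tau_0T\le s\le\tau_1T}|\xi_s|=o_*(1)$.
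\end{lemma}
\begin{proof}
Write $N_a(\mu)=\mathbf n^Ta$, and put $Y_s=1+\mathbf n^T\tht_s$ and $\gamma_s=\mathbf n^TP_{s+1}\ph_s$. Then $q_s=I_sP_s\bar{\mathbf n}$, and
\[
\Delta Y_s=\gamma_se_{s+1},\qquad |\xi_{s+1}|=I_{s+1}|\gamma_s|,\qquad |\gamma_s|^2(1+h_s)\lesssim\kappa_s.
\]
Put $b=e^{-\sqrt J}$. By~\eqref{oneplus}, $|Y_s|\le b$ at cancelling times.

We use a discrete form of Tanaka's formula. The convex function $\Psi(Y)=\sqrt{|Y|^2+b^2}$ has gradient of norm at most one, and Hessian at least $(c/b)I$ on $|Y|\le b$. Sum its increments over $t_0\le s<2^{3J}$. The endpoint terms are $O(\sqrt J)$, and so is $\sum|\gamma_s\varepsilon_s|$, by~\eqref{ls}. The martingale term has bounded variance, so it is $O(J)$ by Chebyshev's inequality and the Borel--Cantelli lemma. Therefore
\[
\sum_{s:\,|Y_s|,|Y_{s+1}|\le b}|\gamma_s|^2e_{s+1}^2\lesssim bJ.
\]

The times with $|e_{s+1}|<1/\log s$ have density zero, because the noise density is bounded. So, after removing $o(T)$ times from $[\tau_0T,\tau_1T]$, the sum of $|\xi_s|^2$ is $\approx0$. On the removed times it is $O_*(1)$, by averaging~\eqref{schur} over $j$. Apply the Cauchy--Schwarz inequality to both sets.
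\end{proof}

\subsection{The rescaled regression}
Multiply every signal by $\lambda^s$ and replace every polynomial $Q(z)$ by $Q(\lambda z)$. Filter identities and sums $\sum_s\bar f_sf_s'$ are unchanged, and now $\nabla=1-z$.

Put $\pi\triangleq\omega^v$ and $\zeta\triangleq M^\circ\chi$, so $\nabla^m\zeta=\pi+N_vw$. Define $X^m\triangleq w+\pi$ and $\nabla X^i=X^{i+1}$ for $0\le i<m$, all vanishing in the remote past. Rescale these sums as for unit root autoregressions~\cite{CW88}:
\[
\X^i(s/T)\triangleq T^{i-m+1/2}X_s^i,\qquad
\pi_T(\tau)\triangleq\sqrt T\,\pi_{\lceil\tau T\rceil},\qquad
G(\tau)\triangleq\int_0^\tau\X\X^*.
\]
Here $\X=(\X^0,\dots,\X^{m-1})^T$ is interpolated linearly. By~\eqref{vdef}, $\sum_{s\le2^{3J}}|\pi_s|^2\lesssim J$.

\begin{lemma}\label{l:tight}
The following quantities are $O_*(1)$: the $C^{1/4}$ norms on $[0,\tau_1]$ of $\X$, of $\int_0^\cdot|\pi_T|$ and of the rescaled partial sums of $w$; the $L^2[\tau_0,\tau_1]$ norm of $\pi_T$; and $\norm{G(\tau_0)^{-1}}$. All but the last are at most $J^C$ at every scale.
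\end{lemma}
\begin{proof}
Let $\varpi_i$ be the $\ell^2$ norm of $\pi$ on $(2^i,2^{i+1}]$, and let $b_i$ be as in Lemma~\ref{l:noise}(iii). The H\"older norms are at most
\[
C+C\sum_{i\le j+\log_2\tau_1}2^{(i-j)/4}(b_i+\varpi_i).
\]
Since $\sum_{i<3J}(b_i+\varpi_i^2)\lesssim J$, all claims except the one about $G$ follow.

If that claim fails, then $\lambda_{\min}(G(\tau_0))$ tends to zero on a positive fraction of scales along some sequence of $J$. Use Lemma~\ref{l:noise}(iv) with a sequence $L_k$ for which $\sum_k1/\log L_k$ is sufficiently small. We can then select scales such that, on $[\tau_0/2,\tau_0]$, $\X$ converges uniformly and $\pi_T$ converges weakly in $L^2$. Moreover, the limit of the rescaled noise sum has squared increments summing to at least $c>0$ on the partition into $L_k$ equal parts, for every $k$. It is therefore not in $H^1$.

But the limit of $\X$ satisfies a nontrivial linear relation, and each of its components is the derivative of the preceding one. Hence it is smooth. The limiting noise sum differs from its last component by the primitive of an $L^2$ function, which is a contradiction.
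\end{proof}

From now on we discard the $o(J)$ scales with $\norm{G(\tau_0)^{-1}}>J$, and take $t\in[\tau_0T,\tau_1T]$. Write $N_v=1+\nabla N_1$. Summing $\nabla^m\zeta=X^m+\nabla N_1w$ gives
\begin{equation}\label{zeta}
\nabla^{m-1}\zeta=X^{m-1}+N_1w,\qquad
\nabla^i\zeta=X^i+O(J^CT^{m-i-3/2})\quad(i<m-1).
\end{equation}

\begin{lemma}\label{l:decomp}
If $\norm a_t\le J^C$, there is $k(a)\in\C^m$ with $|k(a)|\le J^C$ such that
\begin{align}
\omega_s^a&=N_a(1)\pi_s+T^{-1/2}k(a)^T\X(s/T)+o_s,\qquad s\le t,\label{dec1}\\
\frac{T^mM_a(1-x/T)}{M^\circ(1)}&\approx N_a(1)x^m+\sum_{i<m}k_i(a)x^i,\qquad |x|\le J^C.\label{dec2}
\end{align}
The remainder $o_s$ has $\ell^2$ norm and partial sums at most $J^C$. Consequently $T^{-1/2}\sum_{s\le t}\overline{\X(s/T)}\,o_s\approx0$.
\end{lemma}
\begin{proof}
Write $M_a=\sum_{i<m}\mathsf m_i\nabla^i+\nabla^mM^+$, and put $\Gamma=M^+N_v-M^\circ N_a$. By~\eqref{elim},
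\begin{equation}\label{dec0}
M^\circ\omega^a=\sum_{i<m}\mathsf m_i\nabla^i\zeta+M^+\pi+\Gamma w,\qquad
\nabla^m\Gamma=[a,v]-N_v\sum_{i<m}\mathsf m_i\nabla^i.
\end{equation}
By~\eqref{cross}, $|[a,v]|\le J^CT^{-1/2}$. Reduce the second identity modulo $\nabla^m$ and use $N_v(1)=1$. It follows that the $\mathsf m_i$, and then $\Gamma$, are $O(J^CT^{-1/2})$. In particular
\[
M^+(1)=M^\circ(1)N_a(1)+O(J^CT^{-1/2}).
\]

Put $k_i(a)=\mathsf m_iT^{m-i}/M^\circ(1)$, which gives~\eqref{dec2}. The first identity in~\eqref{dec0} bounds the $\ell^2$ norm of $\sum_i\mathsf m_i\nabla^i\zeta$ by $J^C$. Together with~\eqref{zeta} and the bound on $G^{-1}$, this gives $|k(a)|\le J^C$.

To obtain~\eqref{dec1}, replace $M^\circ$ and $M^+$ in~\eqref{dec0} by their values at $1$, and replace $\nabla^i\zeta$ by $X^i$. The first changes produce telescoping terms. The other errors are $\Gamma w$, a multiple $O(J^CT^{-1/2})$ of $\pi$, and terms bounded by $J^C/T$. Each has the stated bounds. For the last assertion, approximate $\X$ by a step function with $O(T^{1/4})$ steps.
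\end{proof}

For $i<m$, define $b^i\in\C^d$ by $M_{b^i}=M^\circ\nabla^i$. Then $|b^i|\le J^C$ and
\begin{equation}\label{bi}
\omega^{b^i}=\nabla^i\zeta-N_{b^i}w.
\end{equation}

\begin{lemma}\label{l:vanish}
We have $\sup_{\tau\le1}|\int_0^\tau\pi_T|=o_*(1)$, and $k(q_t)=o_*(1)$ uniformly in $t$.
\end{lemma}
\begin{proof}
Subtract from $b^i$ the multiple of $v$ that makes the constraint functional $\mathbf n$ vanish. The resulting vector is orthogonal to $q_t$ for $\norm\cdot_t$. By~\eqref{zeta} and~\eqref{bi}, this says that $T^{-1/2}\sum_{s\le t}\overline{\X(s/T)}\,\omega_s^{q_t}\approx0$. Since $N_{q_t}(1)\approx1$, equation~\eqref{dec1} yields
\[
k(q_t)\approx k_T(t/T),\qquad k_T(\tau)\triangleq-\overline{G(\tau)}^{\,-1}\int_0^\tau\overline\X\,\pi_T.
\]
By Lemma~\ref{l:tight}, $k_T=O_*(1)$ on $[\tau_0,\tau_1]$.

Split $[\tau_0T,\tau_1T]$ into $O(T^{1/4})$ windows $(s',s'']$ of length at most $T^{3/4}$. For $s$ in such a window, orthogonality gives $\norm{q_{s''}-q_s}_s^2\le I_{s''}-I_{s'}$. Hence
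\[
|\omega_s^{q_{s''}}-\xi_s|^2\le(I_{s''}-I_{s'})\frac{h_{s-1}}{1+h_{s-1}}.
\]
By~\eqref{ls} and~\eqref{schur}, the moduli of these differences sum to $O(T^{3/8}J)$ over all windows. Apply~\eqref{dec1} to $q_{s''}$ on each window and use Lemma~\ref{l:sparse}. We find that
\[
\xi_T^\circ\triangleq\pi_T+k_T^T\X
\]
has a primitive of uniform norm $o_*(1)$ on $[\tau_0,\tau_1]$. Its $L^2$ norm is $O_*(1)$. Differentiation gives $k_T'=-\overline G^{\,-1}\overline\X\,\xi_T^\circ$. Since $\overline G^{\,-1}\overline\X$ has H\"older norm $O_*(1)$, the oscillation of $k_T$ on $[\tau_0,\tau_1]$ is $o_*(1)$.

For $L=2^l$, rescaling gives $k_{T,i}(L)=L^{i-m}k_{LT,i}(1)$, and hence
\[
|k_T(1)|\le L^{-1}|k_{LT}(1)|+o_*(1).
\]
Shifting $j$ by $l$ does not affect the $O_*(1)$ bound. Letting $L\to\infty$ gives $k_T=o_*(1)$. Thus the primitive of $\pi_T$ is $o_*(1)$ on $[\tau_0,1]$. Finally let $\tau_0\to0$ and use Lemma~\ref{l:tight}.
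\end{proof}

\subsection{An energy inequality and the contradiction}
Let $E$ be the last coordinate vector of $\C^m$.
\begin{lemma}\label{l:barrier}
If $t=\tau T$ is good and cancelling, then
\begin{equation}\label{barrier}
\X(\tau)^*G(\tau)^{-1}\X(\tau)\le\sigma^2\tau\,E^*G(\tau)^{-1}E+O(1/J).
\end{equation}
\end{lemma}
\begin{proof}
The LS normal equation gives $\sum_{s\le t}\overline{\omega_s^{b^i}}\,(w_s-\omega_s^{\tht_t})=O(J^C)$. Divide by $T^{m-i}$. We may replace $\omega_s^{b^i}$ by $X_{s-1}^i$ with error $\approx0$. For $i<m-1$ this follows from~\eqref{zeta} and~\eqref{bi}. For $i=m-1$, the difference is $\pi+(1+N_1-N_{b^i})w$. The filter here has no constant term, because $N_v(0)=N_{b^i}(0)=0$. So Lemma~\ref{l:noise}(i) applies to its correlation with $w$.

Put $k=k(\tht_t)$. Since $N_{\tht_t}(1)\approx-1$, equation~\eqref{dec1} now gives
\[
T^{-1/2}\sum_{s\le t}\overline{\X((s-1)/T)}\,(w_s+\pi_s)\approx\overline{G(\tau)}\,k.
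\]
Let $F$ be the companion matrix with last row $k^T$ and characteristic polynomial $D(x)=x^m-\sum_ik_ix^i$. The last display says that $\sum\Delta\X\,\X^*\approx FG$, where the increments are taken on the grid $s/T$. Also $\sum\Delta\X\,\Delta\X^*\approx\sigma^2\tau EE^*$. Therefore
\begin{equation}\label{lyap}
\X(\tau)\X(\tau)^*\approx FG+GF^*+\sigma^2\tau EE^*.
\end{equation}
Multiply by $G^{-1}$ and take traces. To prove~\eqref{barrier}, it suffices to show that every zero $x_0$ of $D$ has real part at most $1/J$.

Suppose that $\operatorname{Re}x_0>1/J$. Let $l$ be the row of coefficients of $D(x)/(x-x_0)$. Then $lF=x_0l$ and $lE=1$, so~\eqref{lyap} gives
\begin{equation}\label{big}
|l\X(\tau)|^2\ge\sigma^2\tau/2.
\end{equation}
By~\eqref{dec2} and Rouch\'e's theorem, $M_{\tht_t}$ has a zero $z_0=1-x_0'/T$ with $x_0'\approx x_0$. Since $|x_0|\le J^C$, we have $|z_0|<1$. Put $Q=M_{\tht_t}/(z-z_0)$ and $\eta=Q\chi$, with the data extended by the plan. The plan decays, so telescoping gives
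\[
\eta_t=\sum_{s>t}z_0^{s-t-1}(M_{\tht_t}\chi)_s.
\]

By~\eqref{ext}, the generating function of $(w_s)_{s>t}$ is a polynomial of norm at most $J^C$ divided by $\Pi_t$. By~\eqref{elim}, \eqref{ext} and~\eqref{oneplus}, that of $((M_{\tht_t}\chi)_s)_{s>t}$ is obtained by multiplying by $\Ah_t\beta+\Bh_t\alpha$ and adding a polynomial of norm at most $J^C$. By~\eqref{spec}, it is bounded by $J^C$ on the disc. Hence $|\eta_t|\le J^C$.

The recursion $\eta_{s-1}=z_0\eta_s+(M_{\tht_t}\chi)_s$ gives the same bound at the preceding $d$ times. Thus $(Q\zeta)_t=(M^\circ\eta)_t=O(J^C)$. Expand $Q$ in powers of $\nabla$. The powers of order at least $m$ contribute $O(J^C)$. By~\eqref{dec2} and~\eqref{zeta}, the others contribute $\sqrt T\,M^\circ(1)$ times a quantity $\approx l\X(\tau)$. So $l\X(\tau)\approx0$, contradicting~\eqref{big}.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems~\ref{t:main} and~\ref{t:cost}]
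Suppose that $|\X^{m-1}(\tau)-L\tau|\le4$ on $[0,1]$. For large $L$ and $T$, $\X/L$ is uniformly close to $(\tau^{m-i}/(m-i)!)_{i<m}$. These functions are linearly independent. On $[1/2,1]$, the left side of~\eqref{barrier} is then at least $c>0$, whereas $E^*G^{-1}E=O(L^{-2})$. Fix a deterministic $L$ for which this violates~\eqref{barrier}. Every late interval $[T/2,T]$ contains a good cancelling time. It therefore suffices to obtain this bound on $\X^{m-1}$ on a positive fraction of scales.

Return to the unrotated signals. We first estimate $\lambda$ from the past. Let $\widehat\lambda$ be the radial projection of the zero of $M_{q_{\tau_0T}}$ nearest to $\mu$. For each candidate $\mu$, it is $\F_{\tau_0T}$-measurable. By the proof of Lemma~\ref{l:decomp} and Rouch\'e's theorem, this polynomial has exactly $m$ zeros within $J^{-C}$ of $\lambda$. By~\eqref{dec2} and Lemma~\ref{l:vanish}, they are within $o_*(1)/T$ of $\lambda$. Hence
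\begin{equation}\label{freq}
T|\widehat\lambda-\lambda|=o_*(1).
\end{equation}
If this estimate lies within $T^{-1/2}$ of $\pm1$, replace it by $\sqrt{-1}$. This does not affect~\eqref{freq} when $\lambda\ne\pm1$. To cover $\lambda=\pm1$, add the two constant candidates $\widehat\lambda=\pm1$.

Consider the event
\[
\sup_{\tau_0\le\tau\le1}\Bigl|T^{-1/2}\sum_{\tau_0T<s\le\tau T}\widehat\lambda^{\,s}w_s-L(\tau-\tau_0)\Bigr|\le1.
\]
Given $\F_{\tau_0T}$, the partial sums converge to a real or circular complex Brownian motion, uniformly over the permitted values of $\widehat\lambda$. For large $T$ the event therefore has conditional probability at least $p_L>0$, with $p_L$ independent of $\tau_0$. Apply Azuma's inequality in the residue classes of $j$ modulo $\log_2(1/\tau_0)$, and then the Borel--Cantelli lemma. For all large $J$ and all candidates, the event occurs on a fraction at least $p_L/2$ of the scales.

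By Lemma~\ref{l:tight}, we can choose $\tau_0\le1/L$ so that the rescaled sums of $\lambda^sw_s$ are at most $1$ on $[0,\tau_0]$, outside a fraction $p_L/4$ of the scales. By~\eqref{freq} and summation by parts, replacing $\widehat\lambda$ by $\lambda$ changes the sums above by $o_*(1)$. By Lemma~\ref{l:vanish}, $\pi$ also contributes $o_*(1)$. Thus $|\X^{m-1}(\tau)-L\tau|\le4$ on $[0,1]$ on a fraction at least $p_L/4-o(1)$ of the scales. This is the required contradiction.

Hence $\bar\Pi$ has no zero in the closed disc, and $g(\thh_t)$ is bounded under~\eqref{slow}. Lemma~\ref{l:fast} covers the other paths, and Lemma~\ref{l:crit} gives both theorems.
\end{proof}

\section{Conclusion}
Ordinary LS with certainty-equivalent LQ feedback stabilizes every minimal scalar ARX plant almost surely, from a generic initial estimate. The estimated models remain uniformly stabilizable without being modified. The proof uses a single input, white noise and the correct model order. It does not cover colored noise or overparameterized models.

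\appendix
\section{Noise Estimates}
For a block $(2^i,2^{i+1}]$ and $|\lambda|=1$, let $B_i^\lambda(\tau)$, $1\le\tau\le2$, be the linear interpolation of $2^{-i/2}\sum_{2^i<s\le\tau2^i}\lambda^sw_s$.

\begin{lemma}\label{l:noise}
The following hold almost surely.
\begin{enumerate}
\item[(i)] For intervals $I\subset[1,n]$, $\sum_{s\in I}w_s^2\lesssim|I|+\log n$. For fixed $k$,
\[
\sum_{s\le n}w_sw_{s-k}=\sigma^2n\mathbf 1_{k=0}+O(\sqrt n\log n).
\]
For large $n$, $|I|\ge n^{1/9}$ and $\deg Q\le k$, we have $\sum_{s\in I}|(Qw)_s|^2\gtrsim|I||Q|^2$.
\item[(ii)] Let $\mathcal Q_T$ be deterministic families of at most $T^C$ polynomials of degree at most $\sqrt T$. Uniformly in $Q\in\mathcal Q_T$, $|(Qw)_s|\ge|Q|/\log T$ for all but $o(T)$ times $s\in[T,2T]$.
\item[(iii)] If $b_i(\lambda)$ is the $C^{1/3}$ norm of $B_i^\lambda$, then $\sup_\lambda\sum_{i<3J}b_i(\lambda)\lesssim J$.
\item[(iv)] Let $L\ge2$ be a power of two. For large $J$ and every $\lambda$, the squared moduli of the increments of $B_i^\lambda$ over $L$ equal subintervals sum to at least $\sigma^2/3$, except for at most $CJ/\log L$ indices $i<3J$. The constant is independent of $L$.
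\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Bernstein's inequality for $w_s^2$ and $w_sw_{s-k}$, and a union bound over intervals.

For (ii), real linear combinations of the $w_s$ with unit coefficient norm have uniformly bounded densities~\cite{RV15}. Each time is therefore exceptional with probability $O(1/\log T)$. Apply Hoeffding's inequality in residue classes modulo $\lfloor\sqrt T\rfloor+1$, and a union bound.

For (iii), chaining gives $\sup_{i,\lambda}\mathbb Ee^{b_i(\lambda)}<\infty$, and different blocks are independent. Use Markov's inequality and a net of mesh $2^{-9J}$ on the circle. Passing to the net changes each $b_i$ by $o(1)$.

For (iv), when $2^i\ge L$ the sum has mean $\sigma^2$ and variance $O(1/L)$. The probability that it is below $\sigma^2/2$ in $\eta J$ blocks is at most $2^{3J}(C/L)^{\eta J}$. Use the same net, with $\eta$ a large multiple of $1/\log L$. In each case the Borel--Cantelli lemma finishes the proof.
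\end{proof}

\section{Algebraic Estimates and Well-Posedness}\label{app:alg}
Let $\delta_0(\vt)$ be the Sylvester determinant of $a\mapsto a_BA_\vt-a_AB_\vt$. On $\{\delta_0\ne0\}$ the model is coprime and $g$ is locally bounded, so $K$ is continuous by Lemma~\ref{l:value}. It is also semialgebraic, being defined by the stabilizing solution of a Riccati equation. Every semialgebraic function satisfies a nontrivial polynomial equation~\cite[Chapter~2]{BCR98}. By continuity, each entry $K_i$ thus satisfies $F_i(\vt,K_i(\vt))=0$ for some polynomial $F_i$ that is squarefree over $\R(\vt)$.

Define $\delta$ as the product of $\delta_0$ with the leading coefficients and discriminants of the $F_i$. Cauchy's bound for roots gives
\begin{equation}\label{gain}
|K(\vt)|\lesssim1+(1+|\vt|)^C/|\delta(\vt)|.
\end{equation}
Consider a real line in parameter space and a complex disc, centered on that line, in which $\delta$ has no zero. The roots of $F_i$ are finite and simple there. So $K$ extends holomorphically from the real diameter to the disc.

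If $\delta(\thh_t)\ne0$, then $\delta(\thh_{t+1})$ is a nonzero polynomial in $e_{t+1}$ with $\F_t$-measurable coefficients. Since $e_{t+1}$ has a conditional density, \eqref{init} implies $\delta(\thh_t)\ne0$ for all $t$ almost surely. The regulator is therefore well defined.

The next lemma is a form of the Bernstein inequality for algebraic functions~\cite{RY97}. We include a proof.

\begin{lemma}\label{l:bern}
Let $f$ be holomorphic for $|e|<2$ and satisfy $F(e,f(e))=0$, where $F\ne0$ is a polynomial of degree at most $k$. If $|f|\le1$ on a subset of $[-1,1]$ of measure at least one, then $|f(0)|\le C_k$.
\end{lemma}
\begin{proof}
Otherwise take such functions with $|f_n(0)|\to\infty$, and divide each by its maximum modulus on $|e|\le3/2$. A subsequence of the resulting functions $\hat f_n$ converges locally uniformly on $|e|<3/2$. The limit vanishes on a set of positive measure in $[-1,1]$, so it is zero.

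We may assume that the defining polynomials of the $\hat f_n$, normalized to unit norm, converge to $f^jF_1(e,f)$ with $F_1(\cdot,0)\not\equiv0$. Choose a compact connected set $\Gamma\subset\{|e|<2\}$ that avoids the zeros of $F_1(\cdot,0)$, meets the unit disc, and contains a circle about $0$ of radius greater than $3/2$. For small $\eta<1$ and large $n$, $|\hat f_n|\ne\eta$ on $\Gamma$. By connectedness $|\hat f_n|<\eta$ there. The maximum principle contradicts the normalization.
\end{proof}

\begin{lemma}\label{l:growth}
Let $\chi$ vanish in the remote past. Suppose that for every large $n$ there is a polynomial $Q_n$ of degree at most $d$ with $|Q_n|=1$ and $\norm{Q_n\chi}_{\ell^2(-\infty,n]}\le e^{Cn}$. Then $\chi$ grows at most exponentially.
\end{lemma}
\begin{proof}
Let $\ell$ be the least degree bound for which the hypothesis holds with some constant $C_0\ge1$ in the exponent. We may assume $\ell\ge1$. Let $\sigma_n$ be the least singular value of the matrix with columns $\vec\chi_s=(\chi_s,\dots,\chi_{s-\ell+1})^T$, $s\le n$. It is nondecreasing, and minimality gives $\limsup_nn^{-1}\log\sigma_n=\infty$.

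Multiply by unimodular constants so that $Q_n(0)\ge0$, and put $\gamma_n=e^{C_0(n+1)}/\sigma_{n-1}$. The polynomial $(Q_{n+1}(0)Q_n-Q_n(0)Q_{n+1})/z$ has degree less than $\ell$. Hence its norm is at most $(Q_n(0)+Q_{n+1}(0))\gamma_n$. If $\gamma_n<1/2$, then $Q_n(0)\ne0$, since otherwise $Q_n/z$ contradicts the definition of $\sigma_{n-1}$. In that case
\begin{equation}\label{stab}
Q_{n+1}(0)/Q_n(0)=1+O(\gamma_n),\qquad |Q_{n+1}-Q_n|=O(\gamma_n).
\end{equation}

Fix a small $r>0$. If $Q_n$ has degree less than $\ell$, or a zero $z_0$ with $|z_0|\ge r$, then $\sigma_n\lesssim nr^{-n}e^{C_0n}$. In the second case this follows on dividing by $1-z/z_0$. Choose a large $N$ with $\sigma_N\ge e^{kN}$, where $k$ is large in terms of $r$ and $C_0$. Then $Q_{N+1}$ is within $O(r)$ of a unimodular multiple of $z^\ell$.

As long as $Q_n$ has this property, the relation for $Q_n$ gives $\vec\chi_{s-\ell}=F_n\vec\chi_s$ for $s\le n$, up to an $\ell^2$ error $O(e^{C_0n})$, with $\norm{F_n}=O(r)$. Thus
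\[
\sigma_{n-\ell}\le O(r)\,\sigma_n+O(e^{C_0n}).
\]
For small $r$, induction gives $\sigma_n\ge e^{kN+2C_0(n-N-\ell)}$ for all $n\ge N$. Indeed, this bound makes $\sum_{n>N}\gamma_n$ much smaller than $r$, so~\eqref{stab} preserves the property of $Q_n$. By~\eqref{stab} again, $\inf_{n>N}Q_n(0)>0$. Therefore $|\chi_n|\lesssim\max_{1\le i\le\ell}|\chi_{n-i}|+e^{C_0n}$, which proves the lemma.
\end{proof}

\end{document}
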